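\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\Ch}{\mathfrak{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cc}{\mathfrak{c}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\av}{av}

\begin{document}

\title[Finiteness of surfaces with a modular embedding]{Finiteness of surfaces with a modular embedding and applications}
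\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in each signature only finitely many conjugacy classes of semi-arithmetic Fuchsian groups admit a modular embedding. No bound is assumed on the arithmetic dimension or on the degree of the invariant trace field. In particular, only finitely many closed hyperbolic surfaces of a given genus admit a modular embedding, and only finitely many lattices of a given signature are Veech groups, even when translation surfaces of all genera are allowed. The main tool is a theorem on character varieties, which produces an integer polynomial of absolute value less than one on a compact set invariant under two independent pseudo-Anosov maps.
\end{abstract}

\maketitle

\section{Introduction}

Throughout this article, a Fuchsian group is a discrete subgroup $G<\SL(2,\R)$, containing $-I$, such that the orbifold $G\backslash\Hyp$ has finite area. Its \emph{signature} records the genus, the number of cusps and the orders of the cone points. Borel \cite{Bor81} and Takeuchi \cite{Tak83} proved that each signature contains only finitely many conjugacy classes of arithmetic groups. We want to know how far beyond arithmetic groups this finiteness extends.

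It fails for the semi-arithmetic groups of Schmutz Schaller and Wolfart \cite{SSW00}, since there are infinitely many semi-arithmetic closed surfaces of every genus $g\geq2$ \cite{CD22}. The semi-arithmetic groups which occur in algebraic geometry have a further property, namely they admit a \emph{modular embedding} (see Subsection \ref{semi}). This class contains the arithmetic groups, the triangle groups \cite{CW90}, the groups which uniformize Teichm\"uller curves \cite{Mol06} and the cocompact examples of \cite{Sto25}.

Belolipetsky, Cosac, D\'oria and Teixeira Paula \cite{BCDT} showed that there are finitely many semi-arithmetic groups with bounded area, stretch and arithmetic dimension. D\'oria and Paiva \cite{DP24} bounded by $g^{Cg}$ the number of semi-arithmetic closed surfaces of genus $g$ with stretch at most $L$ and invariant trace field of degree at most $d$, where $C=C(d,L)$. A modular embedding forces the stretch to be $1$, but it gives no evident control on the degree or on the arithmetic dimension. Without such control, Lam \cite{Lam22} proved finiteness for the curves of genus two, and for the four-punctured spheres, which carry an irreducible $\SL_2$-local system of geometric origin unipotent at the punctures (see also \cite[Theorem 4.5]{BL26}). In these two cases a degree computation forces the group to be arithmetic. In Subsection \ref{finiteness} we prove the general statement.

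\begin{theorem}\label{main}
For every signature, there are only finitely many conjugacy classes of semi-arithmetic Fuchsian groups of this signature which admit a modular embedding.
\end{theorem}

Thus the genus of a closed surface with a modular embedding bounds the degree of its invariant trace field from above and its systole from below. The theorem becomes false if we bound the area instead of fixing the signature, as the triangle groups show.

Our second result concerns translation surfaces. When the genus of the translation surface is fixed, only finitely many lattices of bounded area occur as Veech groups (see \cite{McM09}, \cite{SW10}). For a given signature we can let the genus vary.

\begin{theorem}\label{veech}
For every signature, only finitely many conjugacy classes of lattices of this signature are Veech groups of translation surfaces of arbitrary genus. In particular, algebraically primitive Teichm\"uller curves of a given signature exist in only finitely many genera.
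\end{theorem}

Both theorems come from a result on the dynamics of mapping class groups. Let $S$ be a surface of genus $g\geq2$ with $n\geq0$ punctures, and let $\Ch$ be the variety of $\SL(2,\C)$-characters of $\pi_1(S)$ with trace $2$ at the punctures. A closed subvariety $Z\subset\Ch$ is of \emph{Fuchsian type} if it is defined and irreducible over $\Q$ and one of its smooth points is the character of a finite area hyperbolic structure on $S$. In Section \ref{small} we prove the following.

\begin{theorem}\label{tool}
Let $Z\subset\Ch$ be of Fuchsian type and let $C\subset Z(\R)$ be compact. Suppose that $Z$ and $C$ are preserved by a group $H$ of mapping classes which contains two independent pseudo-Anosov elements. Then some integer polynomial in the trace functions, not identically zero on $Z$, has absolute value less than $1$ on $C$.
\end{theorem}

The link with Theorem \ref{main} is as follows. Given infinitely many surfaces with a modular embedding, we take a limit of the uniform measures on the Galois orbits of their characters. The limit $\mu$ lives on a variety $Z$ of Fuchsian type and satisfies $\int\log|P|\,d\mu\geq0$ for every integer polynomial $P$ which is nonzero on $Z$. Moreover, there is a positive-dimensional set of complex structures for each of which $\mu$-almost every character underlies a variation of Hodge structure. Among all measures with these properties we choose one with $\dim Z$ maximal. The set of complex structures is then algebraic, its monodromy preserves a compact set of full measure, and this contradicts Theorem \ref{tool}.

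Several ideas are borrowed from other contexts. The inequality satisfied by $\mu$ goes back to Smyth \cite{Smy84}, and Lemma \ref{thin} is an auxiliary polynomial argument in the spirit of \cite{BP89}. Variations of Hodge structure on a moving curve are studied through unstable flat bundles in \cite{LL24} and \cite{Lam22}. The comparison of volumes in Proposition \ref{nobump} is modelled on proofs of arithmetic equidistribution, such as the one in \cite{BB10}. Lemma \ref{recurrence} uses Thurston's horocyclic foliation \cite{Thu86}, and the flatness of length functions which it exploits was observed for the punctured torus in \cite{MR95}. The results closest to Theorem \ref{tool} that we know are the rigidity theorems for automorphisms of algebraic surfaces in \cite{CaDu24} and \cite{Abb24}.

Our proof gives no explicit bound, so the counting problem of \cite{DP24} suggests a question.

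\begin{question}
Is the number of closed surfaces of genus $g$ with a modular embedding at most $g^{Cg}$ for a universal constant $C$?
\end{question}

\section{Preliminaries}

\subsection{Moduli spaces and mapping classes}

We fix $S$ as in the introduction and put $\Gamma=\pi_1(S)$. We write $\T$ for its Teichm\"uller space, $\Mod$ for its pure mapping class group, $\M=\T/\Mod$, and $\overline{\M}$ for the Deligne--Mumford compactification. Measured laminations have compact support, and $L_\nu(X)$ is the length of a closed curve or measured lamination $\nu$ on $X\in\T$. Two pseudo-Anosov classes are \emph{independent} if they have no invariant lamination in common.

Near a point $X_0\in\overline{\M}$ there are holomorphic orbifold coordinates $(x,t)$ given by plumbing \cite{HK14}. Here $x$ deforms the normalization of $X_0$, and the $i$-th node is replaced by the neck $\{z_iw_i=t_i,\ |z_i|,|w_i|<1\}$. Write $t_i=\exp(2\pi\sqrt{-1}\,\tau_i)$. A choice of marking gives a locally biholomorphic map to $\T$ from the region
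\[
|x|<\delta,\qquad |\re\tau_i|<1,\qquad \im\tau_i>1/\delta .
\]
We call this region a \emph{sector} with \emph{vertex} $X_0$, and we identify subsets of $\T$ with their preimages in it. The core curves $\alpha_i$ of the necks are the \emph{pinched curves}. If $X_0$ is smooth, a sector is just a ball. A sequence \emph{tends to the vertex} if $x\to0$ and all $\im\tau_i\to\infty$. If we choose one sector for each vertex, then finitely many of them cover $\M$, by compactness of $\overline\M$.

\begin{lemma}\label{monodromy}
The monodromy group of a non-isotrivial holomorphic family of surfaces of type $(g,n)$ over a Riemann surface of finite type contains two independent pseudo-Anosov elements.
\end{lemma}
\begin{proof}
The group is infinite and irreducible \cite{Shi97}. By \cite{Iva92} it either contains two such elements or is virtually cyclic. In the second case the classifying map to $\T$ descends to an infinite cyclic cover of a Riemann surface of finite type. Bounded harmonic functions on such a cover are constant \cite{LS84}. Since $\T$ is a bounded domain, the family would be isotrivial.
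\end{proof}

\emph{Definable} will mean definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. We need three facts.
\begin{itemize}
\item[(D1)] A definable set is a finite union of connected definable real analytic submanifolds \cite{DM94}. In particular its connected components are definable, and if it is infinite it has a non-isolated point.
\item[(D2)] A Hausdorff limit of compact sets of dimension less than $m$, taken from a definable family, is definable and has dimension less than $m$ \cite{Dri05}.
\item[(D3)] A definable closed complex analytic subset of a complex algebraic variety is algebraic \cite{PS09}.
\end{itemize}

\subsection{Semi-arithmetic groups and modular embeddings}\label{semi}

Let $G^{(2)}$ be the subgroup generated by the squares of a Fuchsian group $G$. We call $G$ \emph{semi-arithmetic} if the traces of $G^{(2)}$ are algebraic integers and generate a totally real number field $F$, the \emph{invariant trace field}. The $F$-span of $G^{(2)}$ is a quaternion algebra. Each real place of $F$ where it splits gives a representation $\rho_i:G^{(2)}\to\SL(2,\R)$, and the number $r$ of these places is the \emph{arithmetic dimension}. The other places give representations into $\SU(2)$.

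A \emph{modular embedding} is a map $(f_1,\ldots,f_r):\Hyp\to\Hyp^r$, with each $f_i$ holomorphic or antiholomorphic, such that $f_i(Tz)=\rho_i(T)f_i(z)$ for all $T$ in a finite index subgroup of $G^{(2)}$. This includes the holomorphic modular embeddings of \cite{SSW00}.

\subsection{Number theoretic facts about characters}

Let $R$ be the ring generated by the trace functions $t_\gamma$, $\gamma\in\Gamma$, on $\Ch$. It is generated by finitely many of them, say $x_1,\ldots,x_p$, which embed $\Ch$ in affine space over $\Q$. Degrees refer to these coordinates. The group $\Mod$ acts on $R$ by ring automorphisms. By the trace identities,
\begin{equation}\label{trace}
t_\gamma\in\Z[x_1,\ldots,x_p]\ \text{ has degree } O(|\gamma|) \text{ and coefficients of size } e^{O(|\gamma|)},
\end{equation}
where $|\gamma|$ is the word length.

Let $\Ch^\circ$ be the set of irreducible characters for which no loop around a puncture is sent to the identity. It is Zariski open and defined over $\Q$. On a smooth subvariety of $\Ch^\circ$ the characters lift locally to holomorphic families of representations, and we use the same letter for a representation and its character. A point of $\Ch^\circ(\R)$ comes either from $\SU(2)$ or from $\SL(2,\R)$, and the alternative is locally constant. The characters of finite area hyperbolic structures on $S$, which we call \emph{Fuchsian}, form an open and closed subset of $\Ch^\circ(\R)$.

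It follows that a $\Q$-irreducible closed subvariety $Z$ is of Fuchsian type exactly when its Fuchsian points are dense for the Zariski topology over $\Q$. Let $Z^\circ$ be the set of smooth points of $Z$ which lie in $\Ch^\circ$. The connected components of $Z^\circ(\R)$ are the \emph{cells} of $Z$. There are finitely many cells, they are open in $Z(\R)$, and they are real analytic manifolds of dimension $\dim Z$.

An \emph{integral measure} is a probability measure $\mu$ on the real points of a variety $Z$ of Fuchsian type, called its \emph{carrier}, such that $\log^+\|x\|$ is integrable and
\begin{equation}\label{smyth}
\int\log|P|\,d\mu\geq0\quad\text{for every }P\in R\text{ which is not identically zero on }Z.
\end{equation}
The basic example is the uniform measure on the Galois orbit of a Fuchsian character whose values are totally real algebraic integers. Its carrier is the orbit itself, and \eqref{smyth} holds because a nonzero algebraic integer has norm of absolute value at least $1$.

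\begin{lemma}\label{limit}
Let $\mu_j$ be integral measures with carriers $Z_j$, and suppose that $\log^+\|x\|$ is uniformly integrable with respect to them. Then a subsequence converges weakly to an integral measure whose carrier contains every $Z_j$ of the subsequence.
\end{lemma}
\begin{proof}
The sequence is tight, so we may assume $\mu_j\to\mu$. Let $Z$ be a minimal $\Q$-closed set containing $Z_j$ for infinitely many $j$, and keep only these $j$. Then $Z$ is irreducible over $\Q$, and a proper $\Q$-closed subset of $Z$ contains $Z_j$ for only finitely many $j$. Hence $Z$ is of Fuchsian type. If $P$ is nonzero on $Z$, it is nonzero on $Z_j$ for large $j$. By upper semicontinuity and uniform integrability,
$\int\log|P|\,d\mu\geq\limsup\int\log|P|\,d\mu_j\geq0$.
\end{proof}

\begin{lemma}\label{thin}
Let $\mu$ be an integral measure whose carrier $Z$ has dimension $m$. Then $\mu$ is concentrated on the cells of $Z$, and it gives zero mass to every real analytic submanifold of $\R^p$ of dimension less than $m$.
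\end{lemma}
\begin{proof}
By \eqref{smyth}, proper $\Q$-closed subsets of $Z$ have zero mass, which gives the first claim. For the second, it suffices to treat the image $Y$ of $[-1,1]^k$, with $k<m$, under a map which is holomorphic and bounded on the polydisc of radius $4$.

For some $c>0$ and all large $N$, there are at least $cN^m$ monomials of degree at most $N$ which are linearly independent on $Z$. They have at least $\exp(cN^{m+1})$ combinations with integer coefficients in $[0,e^N]$. These are bounded by $e^{AN}$ on the polydisc, for some constant $A$.

Fix $K>0$. Up to an error $e^{-KN}$, the Taylor coefficients of order at most $KN$ of such a combination take $\exp(O_K(N^{k+1}))$ values. As $k+1\leq m$, two combinations have the same approximate coefficients when $N$ is large. Their difference $P$ is nonzero on $Z$, and the Cauchy estimates give $|P|\leq e^{(A+1-K)N}$ on $Y$. Everywhere we have $\log|P|\leq 2N(1+\log^+\|x\|)$. So \eqref{smyth} bounds $(K-A-1)\mu(Y)$ independently of $K$, and $\mu(Y)=0$.
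\end{proof}

\section{Small polynomials on invariant sets of characters}\label{small}

In this section we prove Theorem \ref{tool}. Let $Z$, $C$ and $H$ be as in its statement and put $m=\dim Z$. Fix a cell $\cc$ consisting of Fuchsian characters. Let $Z_1$ be the irreducible component of $Z(\C)$ which contains $\cc$, and put $Z_1^\circ=Z_1\cap Z^\circ(\C)$. We write $\|P\|_C=\max_C|P|$, and we assume for a contradiction that
\begin{equation}\label{nosmall}
\|P\|_C\geq1\quad\text{for every }P\in R\text{ which is not identically zero on }Z.
\end{equation}
From this we will deduce that the lengths of the laminations attached to $H$ span a finite-dimensional space of functions on $\cc$. We will then show that this is impossible. The first step is to extend these lengths to all characters.

\begin{lemma}\label{lyapunov}
Let $h\in H$ be pseudo-Anosov with attracting lamination $\nu$. There are a function $u:\Ch(\C)\to[0,\infty)$, invariant under complex conjugation, and finite sets $\F_k\subset R$, containing $1$ and of degree $O(k)$, such that $u$ and $\psi_k=\frac1k\log\max_{f\in\F_k}|f|$ have the following properties.
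\begin{enumerate}
\item On Fuchsian characters, $u$ is a fixed positive multiple of $L_\nu$.
\item $\psi_k\geq u-O(1/k)$ uniformly on $\Ch(\C)$.
\item On $Z_1^\circ$ the function $u$ is upper semicontinuous and the set $\{u>0\}$ is open. On this set $u$ is pluriharmonic and $\psi_k\to u$ locally uniformly.
\item $\psi_k\to0$ uniformly on $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the standard coding of $\nu$ by a self-similar interval exchange \cite{Vee82}. Pass to the cover which orients the foliation whose leaves are stretched by $h$, and replace $h$ by a power whose lift fixes a contracted separatrix. Let $I$ be an initial segment of this separatrix whose endpoint is joined to a singularity by a stretched leaf which does not cross $I$. The first return map to $I$ is an interval exchange. Closing up the return paths along $I$, we attach an element of $\Gamma$ to each exchanged interval $a$, and hence to each word $w$ in these letters. Inducing on $h(I)\subset I$ gives a primitive substitution $\sigma$ such that $\sigma(w)$ represents $h(w)\in\Gamma$.

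Let $W_k$ be the set of subwords of length $k$ of the words $\sigma^j(a)$. Fix a point $o$ in hyperbolic $3$-space and put
\[
u(\rho)=\inf_k\frac1k\max_{w\in W_k}d(o,\rho(w)o),\qquad \F_k=\{1\}\cup\{t_{ww'}:w,w'\in W_k\}.
\]
By subadditivity the infimum is a limit, so it does not depend on $o$. The degree bound follows from \eqref{trace}. The words in $W_k$ follow leaves of $\nu$, so unique ergodicity gives (1).

By \cite[Theorem 1.4]{BF21}, for every finite set $W$ of isometries, $\inf_o\max_{w\in W}d(o,wo)$ is at most an absolute constant plus half the largest translation length of a product $ww'$ with $w,w'\in W$. The translation length of a matrix of trace $t$ is at most $2\log^+|t|+2\log2$. This gives (2). In the other direction,
\begin{equation}\label{upper}
k\psi_k(\rho)\leq\max_{w\in W_k}d(o,\rho(w)o)+\log2 .
\end{equation}
In particular $u=\lim\psi_k$ depends only on the character.

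Being locally an infimum of continuous functions, $u$ is upper semicontinuous on $Z_1^\circ$. The subshift of a primitive substitution is linearly repetitive. For such a subshift, every subadditive function of words, divided by the length, converges as the length tends to infinity \cite{Len02}. Thus $d(o,\rho(w)o)/k\to u(\rho)$ uniformly in $w\in W_k$. If $u(\rho)>0$, the cocycle defined by $\rho$ over the subshift has uniform exponential growth, and so it is uniformly hyperbolic \cite{BG09}. Uniform hyperbolicity is an open condition, and the expanding line depends holomorphically on $\rho$. The exponent is therefore an average of logarithms of moduli of nonvanishing holomorphic functions, and it is pluriharmonic (see \cite{Rue79}). Finally, when a subadditive sequence of continuous functions, divided by $k$, has a continuous limit, the convergence is locally uniform. With (2) and \eqref{upper}, this proves (3).

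For (4), let $m_j$ be the least length of a word $\sigma^j(a)$, so that $m_j\to\infty$. Up to a prefix and a suffix of length $O_j(1)$, a word of $W_k$ has the form $\sigma^j(v)$ with $|v|\leq k/m_j$. Hence $h^{-j}(ww')$ has word length $O(k/m_j)+O_j(1)$. Since $h$ preserves $C$, \eqref{trace} gives $\limsup_k\max_C\psi_k=O(1/m_j)$ for every $j$.
\end{proof}

The next proposition is the only place where \eqref{nosmall} is used. It says that a function like $\psi_k$ cannot be raised away from $C$ while remaining plurisubharmonic.

\begin{proposition}\label{nobump}
Let $U\subset Z_1^\circ$ be a closed coordinate ball and let $A,\eta>0$. The following holds for all sufficiently small $\varepsilon>0$. Let $k\geq1$, and let $\F\subset R$ be a finite set of polynomials of degree at most $Ak$ which contains $1,x_1,\ldots,x_p$. Suppose that $\psi=\frac1k\log\max_{f\in\F}|f|$ satisfies $\psi\leq A$ on $U$ and $\psi<\varepsilon$ on $C$. Then there is no continuous plurisubharmonic function $\psi'$ on $Z_1^\circ$ such that
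\[
\psi'-\psi\text{ is bounded},\qquad \psi'\geq\psi+\eta\text{ on }U,\qquad \psi'=\psi\text{ on }\{\psi<\varepsilon\}.
\]
\end{proposition}
\begin{proof}
Write $\av_U$ for the average over $U$. There is a constant $K$, depending only on $Z_1$, $U$ and $C$, such that
\begin{equation}\label{walsh}
\av_U\log|q|\geq\log\|q\|_{C\cap Z_1}-K\deg q
\end{equation}
for all complex polynomials $q$. This is the compactness of normalized quasi-pluri\-sub\-harmonic functions \cite{GZ05}, applied on a resolution of the projective closure of $Z_1$. Let $s$ be the number of irreducible components of $Z(\C)$ and put $\delta=\min\{1,\eta/(4(K+1)A)\}$. We show that any $\varepsilon<\eta(\delta/2)^m/(8s)$ works. Suppose that $\psi'$ exists.

We first replace $\psi'$ by a polynomial. Embed $Z_1$ in the projective space with homogeneous coordinates $\F$. Let $\overline Z$ be a resolution of its closure, and let $\mathcal L$ be the pull-back of $\mathcal O(1)$, trivialized over $Z_1$ by the section $1$. The weight $k\psi'$ extends to a bounded semipositive metric on $\mathcal L$. By the Ohsawa--Takegoshi theorem \cite{Dem12}, there are an ample hermitian line bundle $\mathcal A$ and $c>0$ with the following property. For every $N$, an $L^2$-orthonormal basis $(s_i)$ of $H^0(\overline Z,\mathcal L^N\otimes\mathcal A)$ for the weight $Nk\psi'$ satisfies $\sum|s_i|^2\geq c\,e^{2Nk\psi'}$ on $U$.

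This space has dimension $O(N^m)$. Averaging over its unit sphere, we find a section $s_0$ of norm one with
\[
\av_U(\log|s_0|-Nk\psi')\geq-O(\log N).
\]
Since $\psi'<\varepsilon$ near $C$, the mean value inequality gives $|s_0|=O(e^{\varepsilon Nk})$ over $C\cap Z_1$. We multiply $s_0$ by three nonzero factors which do not depend on $N$: a section of $\mathcal L^{N_0}\otimes\mathcal A^{-1}$, which exists for some $N_0$ because $\mathcal L$ is big; a homogeneous element of the conductor of $\bigoplus H^0(\mathcal L^j)$ into the homogeneous coordinate ring; and a polynomial which vanishes on the other components of $Z(\C)$ but not on $Z_1$. Recall that $\varepsilon<\eta/8$. Taking $N$ large, rescaling and renaming the degree, we obtain a complex polynomial $Q$ of degree at most $N$ in the elements of $\F$ which vanishes on the other components and satisfies
\begin{equation}\label{peak}
\|Q\|_C\leq1,\qquad \av_U(\log|Q|-Nk\psi)\geq\eta Nk/2 .
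\end{equation}

We now compare two volumes. Let $M_d$ be the $\Z[\sqrt{-1}]$-module of functions on $Z(\C)$ spanned by the products of $d$ elements of $\F$, and let $V_d$ be its complex span. As $Z$ is defined over $\Q$, $M_d$ is a lattice in $V_d$, and we normalize its covolume to be $1$. For large $d$, the dimension $r_d$ of $V_d$ is a polynomial in $d$ of degree $m$. Since $C$ consists of real points, \eqref{nosmall} gives $\|P\|_C\geq1$ for all nonzero $P\in M_d$. Let $B$ and $B'$ be the unit balls in $V_d$ of $\|\cdot\|_C$ and of
\[
\|P\|'=\max\Big\{\|P\|_C,\ \max_U|P|e^{-dk\psi}\Big\}.
\]
The products which span $M_d$ satisfy $\|P\|'\leq e^{\varepsilon kd}$. This and Minkowski's theorem give
\begin{equation}\label{minkowski}
\operatorname{vol}B'\geq\frac{(2e^{-\varepsilon kd})^{2r_d}}{(2r_d)!},\qquad \operatorname{vol}B\leq2^{2r_d}.
\end{equation}

For a large integer $j$ put $l=\lfloor\delta jN\rfloor$, $d=jN+l$ and $E=Q^jV_l\subset V_d$. The restrictions of $V_l$ to the $s$ components have the same dimension, since the components are Galois conjugate. Hence $\dim E\geq r_l/s$ and $\liminf_j\dim E/r_d\geq(\delta/2)^m/s$. For $P=Q^jq\in E$ we have $\|P\|_C\leq\|q\|_{C\cap Z_1}$. So \eqref{walsh} and \eqref{peak} give
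\begin{align*}
\log\|P\|'&\geq\av_U(\log|P|-dk\psi)\\
&\geq\log\|P\|_C+\eta jNk/2-(K+1)Akl\ \geq\ \log\|P\|_C+\eta kd/8 .
\end{align*}
With $t=e^{\eta kd/8}$, the convex set $B$ therefore contains $\frac12\big(B'+t(B'\cap E)\big)$. Among the slices of $B'$ parallel to $E$, the central one has the largest volume. By Fubini's theorem,
$\operatorname{vol}B\geq2^{-2r_d}t^{2\dim E}\operatorname{vol}B'$.
Together with \eqref{minkowski}, this yields
\[
\frac{\eta}{8}\cdot\frac{\dim E}{r_d}\leq\varepsilon+O\Big(\frac{\log d}{d}\Big).
\]
Letting $j\to\infty$ contradicts the choice of $\varepsilon$.
\end{proof}

\begin{proposition}\label{rank}
The length functions of the attracting laminations of the pseudo-Anosov elements of $H$ span a space of functions on $\cc$ of dimension at most $m$.
\end{proposition}
\begin{proof}
Take $r$ such laminations, with functions $u_1,\ldots,u_r$ given by Lemma \ref{lyapunov}. Let $\Omega$ be the connected component of $\{u_1>0,\ldots,u_r>0\}\subset Z_1^\circ$ which contains $\cc$. On its universal cover $\widetilde\Omega$ there is a holomorphic map $\Phi$ to $\C^r$ with $\re\Phi_i=u_i$. The cell $\cc$ is maximally totally real, so $d\Phi$ attains its maximal rank over some $z_0\in\cc$. Normalize $\Phi$ to be real there. On a small neighbourhood $D$ of $z_0$, invariant under conjugation, we have $\Phi(\bar z)=\overline{\Phi(z)}$, and $\Sigma=\Phi(D)$ is a complex submanifold of dimension at most $m$. We claim that
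\begin{equation}\label{euler}
\re w\in T_w\Sigma\quad\text{for all }w\in\Sigma.
\end{equation}

Granting this, the relation $\Phi(z)+\Phi(z')\in\operatorname{image}(d\Phi_z)$ holds when $z'=\bar z$. It is a holomorphic condition on $(z,z')$, so it holds on $D\times D$. Taking $z=z_0$, we see that $\Phi(D)$ lies in the linear space $\operatorname{image}(d\Phi_{z_0})$. Since the $u_i$ are real analytic on the connected manifold $\cc$, the proposition follows.

Suppose that \eqref{euler} fails at $w^0=\Phi(z_1)$. We may multiply $u_i$ by a constant $c_i>0$, replacing its sets $\F_k$ by $\F_{\lceil c_ik\rceil}$, and we may add imaginary constants to $\Phi$. So we can assume that $w^0=(1,\ldots,1)$ and that this vector is not tangent to $\Sigma$ at $w^0$. Let $a(w)$ be the mean of the coordinates of $w$, and put
\[
y_i=w_i-a(w),\qquad \beta(w)=\re\Big(a(w)+\sum y_i^2\Big).
\]
As $\sum y_i=0$, we have $\max_i\re y_i\geq|\re y|/r$. Hence, when $|y|\leq1/(2r)$,
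\[
\beta(w)-\max_i\re w_i\leq|\re y|^2-|\im y|^2-|\re y|/r\leq-|y|^2 .
\]
The map $w\mapsto y$ is an immersion on $\Sigma$ near $w^0$. Therefore we can find a ball $\mathcal B$ centred at $w^0$, of radius $\varrho<1/(2r)$, and $0<\eta<1/4$, such that $\Sigma\cap\mathcal B$ is closed in $\mathcal B$ and
\begin{equation}\label{rim}
\beta(w)+4\eta\leq\max_i\re w_i-\eta\quad\text{for }w\in\Sigma\cap\mathcal B\text{ with }|w-w^0|\geq\varrho/2 .
\end{equation}
Let $\mathcal V\subset\widetilde\Omega$ be the component of $\Phi^{-1}(\mathcal B)$ which contains the chosen lift of $z_1$. By the identity theorem, $\Phi(\mathcal V)\subset\Sigma$.

Put $u=\max u_i$, and choose a ball $U$ around $z_1$, lifting to $\mathcal V$, on which $\beta\circ\Phi\geq u-2\eta$. Let $\F$ consist of $x_1,\ldots,x_p$ and of the $r$ sets $\F_k$, and let $\psi=\frac1k\log\max_{\F}|f|$. For large $k$, Lemma \ref{lyapunov} gives $\psi\geq u-\eta$ everywhere and $\psi\leq u+\eta$ on $U$. For $z\in Z_1^\circ$ define
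\[
\psi'(z)=\max\Big\{\psi(z),\ \sup\{\beta(\Phi(\tilde z))+4\eta:\tilde z\in\mathcal V\text{ lies over }z\}\Big\},
\]
where an empty supremum is $-\infty$.

We check that $\psi'$ is continuous and plurisubharmonic. Only points $z$ in the closure of the projection of $\mathcal V$ need attention. At such a point all $u_i\geq1/2$ by upper semicontinuity, so $z\in\Omega$. Over a small ball around $z$, the branches of $\Phi$ differ by imaginary constants and have oscillation less than $\varrho/4$. By \eqref{rim}, only the points of $\mathcal V$ with $|\Phi-w^0|<\varrho/2$ affect $\psi'$, and the sheet through such a point lies entirely in $\mathcal V$. So near $z$ the function $\psi'$ is the supremum of $\psi$ and of a bounded equicontinuous family of pluriharmonic functions, as required.

The difference $\psi'-\psi$ is bounded, because $\beta$ is bounded on $\mathcal B$ and $\psi\geq0$. It is at least $\eta$ on $U$. It vanishes where $\psi<1/4$, since $u<1/2$ there. The ball $U$, the number $\eta$ and a suitable constant $A$ do not depend on $k$, while $\max_C\psi\to0$ as $k\to\infty$. This contradicts Proposition \ref{nobump}.
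\end{proof}

The last ingredient is purely geometric.

\begin{lemma}\label{recurrence}
Let $h$ and $h'$ be independent pseudo-Anosov classes, let $\xi$ be the attracting lamination of $h'$, and let $X\in\T$. Then the sequence $a_k=L_{h^k\xi}(X)$, $k\geq0$, satisfies no linear recurrence with constant coefficients.
\end{lemma}
\begin{proof}
We will find an eventually linear recurrent sequence $b_k$ such that $a_k-b_k$ is positive and decays faster than every exponential. This suffices, because a linear recurrent sequence with such decay has a generating function which is rational and entire, and so it is eventually zero. We are free to restrict $k$ to an arithmetic progression.

Let $\nu$ be the attracting lamination of $h$, with $h\nu=\lambda\nu$ and $\lambda>1$. Let $\Lambda_k\subset X$ be the support of $h^k\xi$, and let $\Lambda$ be a Hausdorff limit of a subsequence. Then $\Lambda$ is compact and contains the support of $\nu$. The complementary regions of $\nu$ are ideal polygons, possibly once punctured. Hence $\Lambda$ is obtained from $\nu$ by adding finitely many isolated leaves, and only finitely many geodesic laminations contain $\nu$. Complete $\Lambda$ to a lamination $\widehat\Lambda$ whose complementary regions are ideal triangles. Passing to an arithmetic progression, we may assume that $h$ preserves $\Lambda$ and $\widehat\Lambda$, and that $\Lambda$ is still the limit of a subsequence.

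Let $\delta_k$ be the largest distance from a unit vector tangent to $\Lambda_k$ to the set of unit vectors tangent to $\Lambda$. A lift to $\Hyp$ of a bi-Lipschitz representative of $h$ sends each geodesic $l$ within bounded distance of a geodesic $h(l)$. By unique ergodicity of $\nu$, it sends a segment of length $T$ in a leaf of $\Lambda$ to a path whose endpoints are at distance $(\lambda+o(1))T$, uniformly as $T\to\infty$. On both sides of any of its points, a leaf $l$ of $\Lambda_k$ stays within distance $1$ of some leaf $l'$ of $\Lambda$ for a length $T=\log(1/\delta_k)-O(1)$. So $h(l)$ stays within bounded distance of $h(l')$ for a length $(\lambda+o(1))T$ on both sides of the corresponding point. Fix $1<\kappa<\lambda$. We conclude that $\delta_{k+1}\leq\delta_k^\kappa$ whenever $\delta_k$ is small enough. Since $\liminf\delta_k=0$, there is $k_0$ such that
\begin{equation}\label{super}
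\delta_k\leq\exp(-\kappa^{k-k_0})\quad\text{for }k\geq k_0 .
\end{equation}

In each triangle of $\widehat\Lambda$, foliate the three spikes by horocyclic arcs, up to the three mutually tangent ones. This extends to a Lipschitz measured foliation of the complement of the central regions of the triangles, whose transverse measure is arc length on the leaves of $\widehat\Lambda$ \cite{Thu86}. On a thin neighbourhood $N$ of $\Lambda$, the foliation is given by local functions $\varphi$, which we extend to be locally constant on the central regions. Each $\varphi$ is $1$-Lipschitz and restricts to arc length on the leaves of $\Lambda$. It is determined, up to an additive constant, by a local orientation of $\Lambda$. Thus $d\varphi$ defines a class in $H^1(N;\mathcal O)$, where $\mathcal O$ is the real local system of orientations of $\Lambda$.

For large $k$ the leaves of $\Lambda_k$ lie in $N$ and are almost parallel to $\Lambda$, so $h^k\xi$ defines a class $[h^k\xi]\in H_1(N;\mathcal O)$. Let $b_k$ be its pairing with $d\varphi$. In other words, we integrate $d\varphi$ in place of arc length along the leaves. Every unit segment of $\Lambda_k$ is $O(\delta_k)$-close to a unit segment of $\Lambda$, so
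\[
0\leq a_k-b_k\leq O(\delta_k)\,a_k=O(\delta_k\lambda^k).
\]
The first inequality is strict. Indeed, $\Lambda_k$ meets $\nu$ transversally, so one of its leaves crosses a triangle of $\widehat\Lambda$ from one side to another. The geodesic containing this segment is not asymptotic to a vertex of the triangle. Hence the variation of $\varphi$ along the segment is strictly less than its length, and the same holds for all nearby segments. By \eqref{super}, $a_k-b_k$ is positive and has the required decay.

It remains to see that $b_k$ is eventually linear recurrent. Take $N$ to be the complement of a large closed disc or punctured disc in each component of $X\setminus\Lambda$. Such sets form a basis of neighbourhoods of $\Lambda$, and the inclusions between them are homotopy equivalences. A representative of $h$ which preserves $\Lambda$ (see \cite[Chapter 6]{CB88}) therefore acts on the finite-dimensional space $H_1(N;\mathcal O)$. For large $k$, the image of $\Lambda_k$ under this representative is homotopic to $\Lambda_{k+1}$ inside $N$, by nearest point projection of each leaf to its geodesic. Thus $[h^{k+1}\xi]=h_*[h^k\xi]$, and the Cayley--Hamilton theorem gives the recurrence.
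\end{proof}

\begin{proof}[Proof of Theorem \ref{tool}]
Assume \eqref{nosmall}, and take independent pseudo-Anosov elements $h,h'\in H$. Replacing $h$ by a power, we may assume that it preserves $\cc$. If $\xi$ is the attracting lamination of $h'$, then $h^i\xi$ is that of $h^ih'h^{-i}$. Proposition \ref{rank} gives a nontrivial relation $\sum_{i=0}^mc_iL_{h^i\xi}=0$ on $\cc$. Evaluating it at the points $h^{-k}X$, with $X\in\cc$, we get a linear recurrence for $L_{h^k\xi}(X)$. This contradicts Lemma \ref{recurrence}.
\end{proof}

\section{Applications}

\subsection{Characters with an equivariant holomorphic map}

For $X\in\T$, let $\Hod(X)$ be the set of characters in $\Ch^\circ(\R)$ of the following two kinds: characters of representations into $\SU(2)$, and characters of representations $\rho$ into $\SL(2,\R)$ which admit a $\rho$-equivariant holomorphic map $f:\widetilde X\to\Hyp$. An antiholomorphic map serves equally well, since conjugating $\rho$ by a reflection does not change its character. By the Schwarz--Pick lemma $f$ is $1$-Lipschitz, so
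\begin{equation}\label{schwarz}
|t_\gamma|\leq2\cosh(L_\gamma(X)/2)\quad\text{on }\Hod(X).
\end{equation}

We describe $\Hod(X)$ by analytic equations. Let $E_{\rho,X}$ be Deligne's canonical extension of the flat bundle of $\rho$ to the compactification of $X$. It has rank $2$ and degree $0$. For $e\geq1$, let $W_e(X)$ be the set of $\rho\in\Ch^\circ(\C)$ such that $E_{\rho,X}$ has a line subbundle of degree at least $e$. Then
\begin{equation}\label{theta}
\rho\in W_e(X)\iff h^0\big(E_{\rho,X}(y_1+\cdots+y_g-ey_0)\big)\geq1\ \text{ for all }y_0,\ldots,y_g,
\end{equation}
where the $y_i$ range over any given open disc in $X$. Indeed, these twists are Zariski dense in $\mathrm{Pic}^{g-e}$. A general one has no sections when $E_{\rho,X}$ is semistable, by Raynaud's theorem for bundles of rank two \cite{Ray82}. In the unstable case, \eqref{theta} follows from the Riemann--Roch theorem applied to the Harder--Narasimhan filtration. By semicontinuity, for $Z$ of Fuchsian type, the condition $\rho\in W_e(X)$ defines a closed complex analytic subset of $Z^\circ(\C)\times\T$.

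\begin{lemma}\label{hodge}
Let $\cc$ be a non-unitary cell of a variety of Fuchsian type. There is an integer $e=e(\cc)\geq1$ such that, inside $\cc\times\T$, the set $\{\rho\in\Hod(X)\}$ is an open and closed subset of $\{\rho\in W_e(X)\}$.
\end{lemma}
\begin{proof}
An equivariant holomorphic map $f$ defines a line subbundle $\mathcal N$ of the flat bundle. Near a cusp we can write $f(\tau+1)=f(\tau)+c$ with $c\neq0$. The function $\exp(2\pi\sqrt{-1}f/|c|)$ is a bounded holomorphic function of $q=\exp(2\pi\sqrt{-1}\tau)$. It follows that $c>0$ and that $f-c\tau$ is holomorphic at $q=0$. So $\mathcal N$ extends to a subbundle of $E_{\rho,X}$.

The derivative of $f$ is a section of $\mathcal N^{-2}\otimes K_X(\text{cusps})$ which does not vanish at the cusps. By the Gauss--Bonnet theorem, $4\pi\deg\mathcal N$ is the area of the pull-back by $f$ of the hyperbolic metric. Hence $e=\deg\mathcal N$ is positive, and $2e$ is the absolute value of the relative Euler number of $\rho$, which is constant on $\cc$. A bundle of rank $2$ and degree $0$ has at most one line subbundle of positive degree, so $f$ is unique.

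To prove closedness, let $(\rho_j,X_j)\to(\rho,X)$, with equivariant maps $f_j$. The generators of $\Gamma$ move the image under $f_j$ of a base point by a bounded amount. As $\rho$ fixes no point of $\partial\Hyp$, these images stay bounded, and Montel's theorem gives a limit map.

To prove openness, let $\rho\in\Hod(X)$ and $(\rho_j,X_j)\to(\rho,X)$ with $\rho_j\in W_e(X_j)$. Choose nonzero maps $\mathcal N_j\to E_{\rho_j,X_j}$ from line bundles of degree $e$. The relative Picard variety is proper. So after normalizing and passing to a subsequence, they converge to a nonzero map $\mathcal N'\to E_{\rho,X}$ with $\deg\mathcal N'=e$, which must be an isomorphism onto $\mathcal N$. The corresponding equivariant maps $f_j$ to $\mathbb P^1(\C)$ then converge to $f$ on compact sets. At each cusp, $c_j\to c>0$ and $f_j-c_j\tau\to f-c\tau$ uniformly near $q=0$. Therefore $f_j$ takes values in $\Hyp$ for large $j$.
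\end{proof}

The next lemma controls these equations when $X$ degenerates.

\begin{lemma}\label{definable}
Consider a sector with pinched curves $\alpha_i$, and a point $\rho_0$ of a cell $\cc$ with $|t_{\alpha_i}(\rho_0)|<2$ for all $i$. There are a compact semialgebraic neighbourhood $\cc'$ of $\rho_0$ in $\cc$ and a smaller sector $\mathcal S$ such that the set $\{(\rho,X)\in\cc'\times\mathcal S:\rho\in W_e(X)\}$ is definable.
\end{lemma}
\begin{proof}
For complex $\rho$ near $\rho_0$ in $Z^\circ$, write the eigenvalues of $\rho(\alpha_i)$ as $\exp(\pm2\pi\sqrt{-1}\,\theta_i)$. Here $\theta_i$ is holomorphic in $\rho$ and takes values in $(0,1/2)$ on $\cc$. On a neck $zw=t$, choose multivalued flat eigensections $v_\pm$, holomorphically in $\rho$, such that $z^\theta v_+$ and $z^{1-\theta}v_-$ are single valued. The marking fixes the branches by $\log z+\log w=2\pi\sqrt{-1}\,\tau$. Put
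\begin{equation}\label{ab}
a=\exp(2\pi\sqrt{-1}\,\theta\tau),\qquad b=\exp(2\pi\sqrt{-1}\,(1-\theta)\tau),
\end{equation}
so that $t=ab$. The sections $s=z^\theta v_+$ and $s'=w^{1-\theta}v_+$ satisfy
\begin{equation}\label{module}
ws=as',\qquad zs'=bs.
\end{equation}
The sections $z^{1-\theta}v_-$ and $w^\theta v_-$ satisfy the same relations with $a$ and $b$ exchanged.

Now let $a_i,b_i$ be independent complex variables near $0$, and consider the plumbing family with $t_i=a_ib_i$. On each neck let $M(a,b)$ be the coherent sheaf with generators $s,s'$ and relations \eqref{module}. It is flat over the parameters, because the matrix of \eqref{module} is injective on $\mathcal O_{\C^2}^2$ for each value of $(a,b)$. It is free on $s$ near $|z|=1$, and free on $s'$ near $|w|=1$. Using the four sections above, we glue $M(a,b)\oplus M(b,a)$ to the canonical extension of the flat bundle of $\rho$ outside the necks. We obtain a flat family of coherent sheaves on a proper family of curves, holomorphic in $(\rho,x,a,b)$ near $(\rho_0,0,0,0)$. For the values \eqref{ab} the sheaf is $E_{\rho,X}$.

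Take the points $y_i$ in a small disc outside the necks. By Grauert's semicontinuity theorem, the condition $h^0\geq1$ in \eqref{theta} is analytic in $(\rho,x,a,b,y)$, and so it is definable on a smaller neighbourhood. The substitution \eqref{ab} is definable, because $\theta$ is real on $\cc'$ and $\re\tau$ is bounded. Quantifying over $y$ proves the lemma.
\end{proof}

\subsection{Finiteness of surfaces with a modular embedding}\label{finiteness}

For an integral measure $\mu$, put
\[
T(\mu)=\{X\in\T:\mu(\Hod(X))=1\}.
\]
We call a cell of the carrier \emph{charged} if it has positive mass. By Lemma \ref{hodge}, $\Hod(X)$ meets each cell in a closed real analytic subset. By Lemma \ref{thin}, this subset is either the whole cell or has zero mass. Thus $X\in T(\mu)$ if and only if $\Hod(X)$ contains all charged cells. Using Lemma \ref{hodge} again, we see that $T(\mu)$ is an open and closed subset of
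\begin{equation}\label{Tmu}
\{X\in\T:\cc\subset W_{e(\cc)}(X)\text{ for every charged non-unitary cell }\cc\}.
\end{equation}
In particular, $T(\mu)$ is a closed complex analytic subset of $\T$.

\begin{proposition}\label{persist}
Let $\mu_j$ be integral measures with carriers $Z_j$, and let $X_j\in T(\mu_j)$ tend to the vertex of a sector. After passing to a subsequence, $\mu_j$ converges to an integral measure $\mu$ such that:
\begin{enumerate}
\item the carrier $Z$ of $\mu$ contains every $Z_j$;
\item the intersection of $T(\mu)$ with a smaller sector is definable;
\item $X_j\in T(\mu)$ for all $j$.
\end{enumerate}
In particular, if the $X_j$ are pairwise distinct, then $T(\mu)$ is not discrete.
\end{proposition}
\begin{proof}
We first verify the hypothesis of Lemma \ref{limit}. We claim that, for each $\gamma\in\Gamma$,
\begin{equation}\label{collar}
\log^+|t_\gamma|\leq A_\gamma\Big(1+\sum_i\log^+\frac1{|t_{\alpha_i}^2-4|}\Big)\quad\text{on }\Hod(X_j),
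\end{equation}
with $A_\gamma$ independent of $j$. This is clear for unitary characters, so let $f$ be an equivariant holomorphic map. Since the $\re\tau_i$ are bounded, $\gamma$ is represented on $X_j$ by a loop made of boundedly many arcs. Each arc either has bounded length, or crosses the collar of a pinched curve $\alpha$ and has length at most $2\log(1/L_\alpha(X_j))+O(1)$. It is enough to bound the diameter of the image under $f$ of a lift of an arc of the second kind.

The element $\alpha$ moves the points of the lifted collar by a bounded amount. If $\rho(\alpha)$ is elliptic, $f$ therefore sends this collar into a disc of radius $\frac12\log^+(1/|t_\alpha^2-4|)+O(1)$ around the fixed point. Otherwise $0\leq t_\alpha^2-4=O(L_\alpha(X_j)^2)$ by \eqref{schwarz}, and the arc itself has length at most $\log^+(1/|t_\alpha^2-4|)+O(1)$. This proves \eqref{collar}.

For a pinched curve $\alpha$ and $N\geq2$, consider
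\[
P_N=\prod_{0\leq a<b<N}\big(t_{\alpha^{b-a}}^2-4\big)\in R .
\]
It does not vanish at Fuchsian characters. When $t_\alpha\in[-2,2]$, $|P_N|$ is the squared modulus of a Vandermonde determinant with entries on the unit circle, so $|P_N|\leq N^N$ by Hadamard's inequality. Also, each factor has absolute value at most $N^2|t_\alpha^2-4|$ when $t_\alpha$ lies in a small real neighbourhood of $[-2,2]$. Since $L_\alpha(X_j)\to0$, \eqref{schwarz} shows that for large $j$
\[
|P_N|\leq N^N\min\{1,N^2|t_\alpha^2-4|\}^{N(N-1)/2}\quad\text{on }\Hod(X_j).
\]
Now \eqref{smyth} gives
\[
\limsup_{j\to\infty}\int\log^+\frac1{N^2|t_\alpha^2-4|}\,d\mu_j\leq\frac{2\log N}{N-1}.
\]
As $N$ is arbitrary, \eqref{collar} shows that $\log^+\|x\|$ is uniformly integrable. Lemma \ref{limit} gives $\mu$ and (1).

By \eqref{schwarz} we have $|t_{\alpha_i}|\leq2$ almost everywhere for $\mu$. By \eqref{smyth}, applied to $t_{\alpha_i}^2-4$, the inequality is strict almost everywhere. So each charged non-unitary cell $\cc$ contains a point of the support of $\mu$ to which Lemma \ref{definable} applies. Let $\cc'$ be the neighbourhood it provides and let $e=e(\cc)$. By analytic continuation, $\cc\subset W_e(X)$ if and only if $\cc'\subset W_e(X)$. Hence the set \eqref{Tmu} is definable in a smaller sector. There $T(\mu)$ is a union of connected components of this set, and (2) follows from (D1).

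For (3), suppose that a charged cell $\cc$ is not contained in $\Hod(X_j)$ for infinitely many $j$, and keep only these $j$. The cell is non-unitary. The interior of $\cc'$ is open in $Z(\R)$ and has positive $\mu$-mass, and the $\mu_j$ live on $Z(\R)$. So $\cc'$ meets $\Hod(X_j)$ for large $j$. By Lemma \ref{hodge} and the connectedness of $\cc$, it follows that $\cc\not\subset W_e(X_j)$. The compact sets $Y_j=\cc'\cap W_e(X_j)$ therefore have dimension less than $\dim Z$, and they belong to a definable family. Let $Y$ be a Hausdorff limit of a subsequence. By (D2), (D1) and Lemma \ref{thin}, $\mu(Y)=0$. But the restriction of $\mu_j$ to $\cc'$ is concentrated on $Y_j$, so the restriction of $\mu$ to the interior of $\cc'$ is concentrated on $Y$. This contradiction proves (3), after discarding finitely many $j$.

The last assertion follows from (2), (3) and (D1).
\end{proof}

\begin{theorem}\label{discrete}
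For every integral measure $\mu$, the set $T(\mu)$ is discrete.
\end{theorem}
\begin{proof}
Suppose not, and choose a counterexample $\mu$ whose carrier $Z$ has the largest possible dimension. Let $T^+$ be the union of the positive-dimensional components of $T(\mu)$. Let $C$ be the closure of the union of the charged cells, which is compact by \eqref{schwarz}. Note that $C$ determines $Z$, the charged cells and $T^+$. The group $\Mod$ acts on integral measures, and $T(\phi\mu)=\phi T(\mu)$.

We claim that every point of $\overline\M$ is the vertex of a sector $\mathcal S$ such that only finitely many varieties $\phi Z$ occur among the $\phi\in\Mod$ with $\phi T^+\cap\mathcal S\neq\emptyset$. Otherwise we can find $\phi_j$, with the $\phi_jZ$ pairwise distinct, and points $X_j\in\phi_jT^+$ tending to the vertex. Since $T^+$ has no isolated points, we can take the $X_j$ pairwise distinct. Proposition \ref{persist}, applied to $\phi_j\mu$, gives a counterexample whose carrier $Z'$ contains infinitely many of the $\phi_jZ$. By maximality of $\dim Z$ they all equal $Z'$, which is absurd.

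Each variety has finitely many cells, so only finitely many sets $\phi C$ and $\phi T^+$ occur for these $\phi$. We shrink $\mathcal S$ so that it avoids the sets $\phi T^+$ which contain no sequence tending to the vertex. The remaining ones are definable in a smaller sector, by Proposition \ref{persist} applied to the constant sequence $\phi\mu$. Finitely many such sectors cover $\M$, and their projections to $\M$ are definable. Hence the image $B$ of $T^+$ in $\M$ is definable. The claim also shows that $\bigcup_\phi\phi T^+$ is a locally finite union in $\T$, so $B$ is a closed complex analytic set of positive dimension. By (D3), $B$ is algebraic.

Choose an algebraic curve in $B$. A finite branched cover of its normalization carries a non-isotrivial holomorphic family. The classifying map, from the universal cover of the base to $\T$, has image in $\bigcup_\phi\phi T^+$. Consider the set of those $\phi C$ for which $\phi T^+$ contains the whole image. By local finiteness and the identity theorem this set is finite and nonempty, and the monodromy permutes it. After passing to a finite cover and changing the marking, we may assume that the monodromy group $H$ preserves $C$, and hence $Z$.

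By Lemma \ref{monodromy}, $H$ contains two independent pseudo-Anosov elements. Theorem \ref{tool} gives $P\in R$, nonzero on $Z$, with $\|P\|_C<1$. As $\mu(C)=1$, this contradicts \eqref{smyth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a signature. Choose a finite cover of the topological orbifold by a surface of genus at least $2$ which is closed or has at least two punctures. For each Fuchsian group $G$ of this signature, lift the corresponding subgroup of $G/\{\pm I\}$ to $\SL(2,\R)$, and let $\Gamma_G\subset G^{(2)}$ be the group generated by the squares of the lifted group. Then $\Gamma_G\backslash\Hyp$ has a fixed topological type $S$. The primitive peripheral elements of $\Gamma_G$ are squares of parabolic elements, so they have trace $2$.

A given surface arises in this way from only finitely many conjugacy classes of groups $G$. Indeed, $G$ normalizes a subgroup of bounded index in $\Gamma_G$. There are finitely many such subgroups, and each has finite index in its normalizer.

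Suppose that $G$ admits a modular embedding. Choose a marking of $X=\Gamma_G\backslash\Hyp$, and let $\chi\in\Ch^\circ$ be the character of $\Gamma_G$. Its values are totally real algebraic integers. Each Galois conjugate of $\chi$ lies in $\Ch^\circ$, and it is either unitary or the character of some $\rho_i$. The map $f_i$ is equivariant under a normal subgroup of finite index in $\Gamma_G$, and so is $\rho_i(\gamma)^{-1}\circ f_i\circ\gamma$ for every $\gamma\in\Gamma_G$. By the uniqueness noted in the proof of Lemma \ref{hodge}, applied on the finite cover, $f_i$ is equivariant under all of $\Gamma_G$. Thus the uniform measure $\mu_G$ on the Galois orbit of $\chi$ is an integral measure, and $X\in T(\mu_G)$.

If there were infinitely many conjugacy classes of such groups, we would get surfaces $X_j$ which are pairwise distinct in $\M$. After passing to a subsequence and choosing the markings, they tend to the vertex of a sector. Proposition \ref{persist} then gives an integral measure $\mu$ for which $T(\mu)$ is not discrete, contradicting Theorem \ref{discrete}.
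\end{proof}

\subsection{Veech groups}

Recall that the Teichm\"uller curve of a translation surface with lattice Veech group is \emph{algebraically primitive} if the degree of its trace field equals the genus of the translation surface.

\begin{proof}[Proof of Theorem \ref{veech}]
By M\"oller's theorem \cite{Mol06}, the trace field of a lattice Veech group is totally real. Moreover, over a finite cover of the Teichm\"uller curve, the Galois conjugates of the uniformizing local system are rank two sub-variations of the weight one integral variation of Hodge structure of the family of curves. In particular the traces are algebraic integers, and the period maps of these sub-variations form a modular embedding. Theorem \ref{main} gives the first assertion. The degree of the trace field is then bounded in terms of the signature, which gives the second.
\end{proof}

\end{document}
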